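\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\textbf{\large On the failure of the Bethe--Sommerfeld property for\\
three dimensional crystals in a constant magnetic field}
\end{center}

\begin{center}
Claude. Autonomous unpublished manuscript
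\end{center}

\begin{abstract}
We study the Schr\"odinger operator in $\R^3$ with a constant magnetic field and a periodic potential. For almost every field and a generic real analytic potential, the spectrum is a Cantor set above some energy. If the potential is also weak, the whole spectrum is a Cantor set. Thus the Bethe--Sommerfeld conjecture is false in almost every constant field. In contrast, if the field is parallel to a lattice vector, then the spectrum contains a half-line for every intensity of the field and every bounded periodic potential.
\end{abstract}

\section{Introduction and the main results}

\noindent{\it Crystals in a constant field.} Let $\Gamma\subset\R^3$ be a lattice with unit cell $Q$ and dual lattice $\Gamma^*=\{\xi:\xi\cdot\Gamma\subset2\pi\Z\}$. Put $e_\xi(x)=e^{i\xi\cdot x}$. Given $B\in\R^3\setminus\{0\}$ and a real, bounded, $\Gamma$-periodic potential $V=\sum_{\xi\in\Gamma^*}\widehat V(\xi)e_\xi$, consider in $L^2(\R^3)$ the operator
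\begin{equation}
H=H_{B,V}:=\Pi^2+V,\qquad \Pi:=-i\nabla-\tfrac12B\times x .
\end{equation}
We write $B=b\omega$ with $b>0$ and $|\omega|=1$. We say that $H$ has the {\it Bethe--Sommerfeld property} if $\sigma(H)$ contains a half-line. This is the case for $V=0$, where the free motion along the field gives $\sigma(H)=[b,\infty)$.

\vspace{0.3cm}

\noindent{\it Fields in general position.} The matrices $\xi\otimes\xi$, $\xi\in\Gamma^*$, generate a lattice $\Gamma^*_2$ in the six dimensional space of real symmetric matrices. We call $B$ {\it Diophantine} if there are $c,\nu>0$ such that
\begin{align}
|\xi\cdot\omega|\geq c|\xi|^{-\nu},\quad |\xi\times\omega|&\geq c|\xi|^{-\nu},&&\xi\in\Gamma^*\setminus\{0\},\label{dio1}\\
{\rm dist}(\omega\cdot\Sigma\omega,\,2b\Z)&\geq c|\Sigma|^{-\nu},&&\Sigma\in\Gamma^*_2\setminus\{0\}.\label{dio2}
\end{align}
Lebesgue almost every $B$ is Diophantine, see the Appendix. For $r>0$, let $\cV_r$ be the Banach space of real $\Gamma$-periodic potentials with
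$|V|_r:=\sum_\xi e^{r|\xi|}|\widehat V(\xi)|<\infty$.
By a Cantor set we mean a nonempty, closed, nowhere dense set without isolated points. It may be unbounded.

\begin{theorem}\label{thm1}
Let $B$ be Diophantine and $r>0$. There is a dense $G_\delta$ set $\mathcal G\subset\cV_r$ such that:

{\rm i}. For every $M\in\N$ there is $E_M<\infty$ with the following property. If $V\in\mathcal G$ and $|V|_r<M$, then $\sigma(H_{B,V})\cap(E_M,\infty)$ is a Cantor set in $(E_M,\infty)$. In particular, the Bethe--Sommerfeld property fails for all $V\in\mathcal G$.

{\rm ii}. There is $\epsilon>0$ such that $\sigma(H_{B,V})$ is a Cantor set whenever $V\in\mathcal G$ and $|V|_r<\epsilon$.
\end{theorem}

\noindent{\bf Remark.} Point (i) needs neither a weak potential nor a strong field. About $E/2b$ Landau bands overlap at the energy $E$, and a gap appears only where all of them are reflected at once. The theorem says that this happens for an open and dense set of energies. We also prove that in both energy ranges $H_{B,V}$ has no eigenvalues, whether $V$ lies in $\mathcal G$ or not.

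\vspace{0.3cm}

Analyticity is not needed if one only asks for gaps at arbitrarily high energies.

\begin{corollary}\label{cor}
Let $k\in\{0,1,\dots,\infty\}$, and let $C^k$ be the space of real $\Gamma$-periodic functions of class $C^k$.

{\rm i}. If $B$ is Diophantine, the Bethe--Sommerfeld property fails for a dense $G_\delta$ set of $V\in C^k$.

{\rm ii}. For every $V$ in a dense $G_\delta$ subset of $C^k$, it fails for a dense $G_\delta$ set of fields $B$.
\end{corollary}

\noindent{\it Fields along a lattice direction.} For a dense set of directions the answer is the opposite one.

\begin{theorem}\label{thm2}
Assume that $B$ is parallel to a nonzero vector of $\Gamma$. Then $H_{B,V}$ has the Bethe--Sommerfeld property for every real, bounded and $\Gamma$-periodic $V$.
\end{theorem}

\noindent{\bf Remark.} The intensity $b$ is arbitrary, so the flux through the unit cell may be irrational. For a generic crystal, the fields with and the fields without the Bethe--Sommerfeld property are therefore both dense.

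\subsection{Previous results and open problems}

A spectral gap of $H_{B,V}$ survives small changes of the field \cite{AS,N1,N2}. Its edges are Lipschitz functions of the intensity. This was proved by Bellissard \cite{Be} for Harper-like operators, by Cornean \cite{Co} for more general kernels and for bounded bands of planar Schr\"odinger operators, and by Cornean and Purice \cite{CP} in any dimension. The present work starts from \cite{Co}, where the gaps are taken as given and an unbounded band is left aside. We ask whether a three dimensional crystal has such a band at all.

Without a field it does. This is the Bethe--Sommerfeld conjecture, proved in dimension three by Skriganov \cite{Sk} and in all dimensions $d\geq2$ by Parnovski \cite{Pa}; see also \cite{DT,HM}. The property persists for periodic vector potentials \cite{PS}, and for generic quasi-periodic trigonometric potentials \cite{KPS}. For a constant field in $\R^3$ it was obtained by Elton \cite{El}, after work of Geyler, Margulis and Chuchaev \cite{GMC}, under the assumption that the fluxes through the faces of the cell are rational multiples of $2\pi$. There are only countably many such fields. All of them are parallel to lattice vectors, so they are covered by Theorem \ref{thm2}. We know of no earlier result which decides the question for other fields.

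Cantor spectrum is a familiar feature of {\it planar} magnetic models and of the related one-frequency operators, see \cite{HS,AJ} and the recent papers \cite{GJY1,GJY2}. In three dimensions, Halperin \cite{Ha} observed that a gap leads to a quantized Hall tensor, and butterfly spectra were found numerically for anisotropic lattice models in tilted fields \cite{KAK}. Theorem \ref{thm1} shows that gaps are typical for the continuous operator, even at high energies.

Our proof has three parts. First we regard $Hu=Eu$ as a quasi-periodic differential equation along the field, and show that $H-E$ is invertible in spaces with a weak exponential weight. We adapt Eliasson's almost reducibility scheme \cite{E1,E2}, removing the nonresonant terms by a fixed point argument as in Hou and You \cite{HY}. The known smallness conditions are not satisfied here, because the number of channels grows like $E$, while the coupling is smaller than their spacing only by a small power of $E$. What saves the first step is that, by \eqref{dio2}, resonances come in clusters of at most eight.

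Second, we show that on a spectral interval the solutions split into right movers and left movers, both analytic in the energy. This is a statement of Kotani type \cite{Ko}, and such statements also drive the proofs in \cite{AJ,GJY1}. We derive it from the convexity of a Fuglede--Kadison determinant, which plays the role of the complexified Lyapunov exponent in Avila's theory \cite{Av}. Third, we show that the splitting cannot survive all periodic perturbations of $V$.

Several problems remain. We do not exhibit a particular potential in $\mathcal G$, and we have no lower bound on the gaps. We also leave open the low energies for strong potentials, and the fields which are neither Diophantine nor parallel to a lattice vector.

\section{Proof of Theorem \ref{thm1}}

We choose coordinates with $\omega=(0,0,1)$. Then $[\Pi_1,\Pi_2]=ib$ and $P:=\Pi_3=-i\partial_3$. The operators $X_1=x_1+\Pi_2/b$ and $X_2=x_2-\Pi_1/b$ commute with $\Pi$. Hence $L^2(\R^3)=l^2(\N_0)\otimes\mathcal K$, where $\Pi_1,\Pi_2$ act on the first factor, $X_1,X_2,x_3,P$ act on $\mathcal K$, and
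$$\Pi_1^2+\Pi_2^2={\rm diag}(\lambda_j),\qquad\lambda_j=(2j+1)b.$$
In this representation
$$e_\xi=D(\xi)\otimes u_\xi,\qquad D(\xi)=e^{i(\xi_2\Pi_1-\xi_1\Pi_2)/b},\qquad u_\xi=e^{i(\xi_1X_1+\xi_2X_2+\xi_3x_3)}.$$
The product $u_\xi u_{\xi'}$ equals $u_{\xi+\xi'}$ up to a phase, and $Pu_\xi=u_\xi(P+\xi_3)$. The next estimate is proved in the Appendix.

\begin{lemma}\label{lemD}
If $\xi_\perp:=(\xi_1,\xi_2)\neq0$, then $|D_{jj'}(\xi)|\leq C_b(1+|\xi_\perp|^{-1})(1+j+j')^{-1/36}$.
\end{lemma}

We drop $B$ from the notation. On the domain of $H_V$ define
$$H_V^\eta:=e^{\eta x_3}H_Ve^{-\eta x_3}=\Pi_1^2+\Pi_2^2+(P+i\eta)^2+V.$$
``Invertible'' always means boundedly invertible. The theorem rests on two propositions.

\begin{proposition}\label{propA}
There are numbers $E_M$ and $\epsilon\in(0,b/4)$ such that the open set
$$\mathcal W:=\{|V|_r<\epsilon,\ E>b/2\}\cup\bigcup_{M\in\N}\{|V|_r<M,\ E>E_M\}\subset\cV_r\times\R$$
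has the following property. For every nonempty $\cU\subset\mathcal W$ there are a nonempty, relatively open $\cU'\subset\cU$ and $\eta_0\in(0,1)$ such that
\begin{equation}\label{inv}
H_V^\eta-E\ \text{ is invertible for all }(V,E)\in\cU'\text{ and }0<|\eta|\leq\eta_0 .
\end{equation}
\end{proposition}

\begin{proposition}\label{propB}
Assume \eqref{inv} and let $(V,E)\in\cU'$. Then:

{\rm i}. $E$ is not an eigenvalue of $H_V$.

{\rm ii}. If $\cU'$ is open in $\cV_r\times\R$, then $E\notin\sigma(H_V)$.
\end{proposition}

Let us deduce the theorem. Taking for $\cU$ a single point, we see that $E$ is not an eigenvalue of $H_V$ when $(V,E)\in\mathcal W$. So it is not an isolated point of the spectrum. Taking $\cU$ open, we see that the closed set $\{(V,E):E\in\sigma(H_V)\}$ has no interior point in $\mathcal W$.

Now let $\mathcal B$ be one of the balls in the definition of $\mathcal W$, and let $I$ be an open interval with rational endpoints such that $\mathcal B\times I\subset\mathcal W$. Then $\{V\in\mathcal B:I\subset\sigma(H_V)\}$ is relatively closed and nowhere dense. We let $\mathcal G$ be the complement of these countably many sets. The spectrum is unbounded, and it lies above $b/2$ if $|V|_r<\epsilon$. Theorem \ref{thm1} follows.

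\subsection{First order systems}

Let $\cJ$ be a finite or countable set of {\it channels}, with weights $c_a>0$. For a series $R=\sum_{\xi\in\Gamma^*}R(\xi)u_\xi$ with matrix coefficients, and for a family $\Psi=(\Psi_a)_{a\in\cJ}$ of vectors of $\mathcal K$, put
$$\|R\|_\rho:=\sum_\xi e^{\rho|\xi|}\sup_{a,a'}\frac{|R_{aa'}(\xi)|}{c_ac_{a'}},\qquad|\Psi|:=\sum_ac_a\|\Psi_a\|.$$
Then $\|(R\Psi)_a\|\leq c_a\|R\|_0|\Psi|$. Let $A$ be a constant matrix, diagonal if $\cJ$ is infinite. We call the system $A+R$ {\it regular at} $\eta\in\R$ if there is a constant $C$ such that
$$|\Psi|\leq C\|F\|_{l^2}\quad\text{whenever}\quad(P+i\eta-A-R)\Psi=F,\quad|\Psi|<\infty,\quad\Psi_a\in{\rm Dom}(P).$$
For finite $\cJ$ this just says that $P+i\eta-A-R$ is bounded from below. The empty system is regular.

The first lemma removes the nonresonant terms and the evanescent channels.

\begin{lemma}\label{lemred}
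Let $A={\rm diag}(p_a)$ and $d=d(a,a',\xi):=\xi_3-p_a+p_{a'}$. Let $\cC\subset\cJ$ be finite, and let $\cN\subset\cC\times\cJ\times\Gamma^*$ contain all triples with $a'\notin\cC$. Assume that $\inf_{\cN}|d|>0$ and that $\eta_1:=\frac12\inf_{a\notin\cC}|\im p_a|\in(0,\infty]$. Assume also that the sums
\begin{equation}\label{sums}
\sum_{a':\,(a,a',\xi)\in\cN}\frac{c_{a'}^2}{|d|},\qquad\sum_{a:\,(a,a',\xi)\in\cN}\frac{c_a^2}{|d|},\qquad\sum_{a\notin\cC}\frac{c_a^2}{|\im p_a|}
\end{equation}
are bounded by a number $\vartheta$ with $\vartheta\|R\|_\rho\leq1/20$. Then there is a series $S$ indexed by $\cC\times\cC$, vanishing on $\cN$ and with $\|S\|_\rho\leq2\|R\|_\rho$, which has the following property: if $|\eta|\leq\eta_1$ and $A|_{\cC}+S$ is regular at $\eta$, then so is $A+R$.
\end{lemma}

\begin{proof}
Let $\pi$ denote the restriction to the rows in $\cC$. For a series $Z$ indexed by $\cC\times\cJ$, let $S_Z$ be its part outside $\cN$. Let $Y_Z$ have the coefficients $-Z_{aa'}(\xi)/d$ on $\cN$ and zero elsewhere. The first two sums in \eqref{sums} give
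$$\|Y_ZR\|_\rho\leq\vartheta\|Z\|_\rho\|R\|_\rho,\qquad\|S_{Z'}Y_Z\|_\rho\leq\vartheta\|Z'\|_\rho\|Z\|_\rho,\qquad|Y_Z\Psi|\leq\vartheta\|Z\|_0|\Psi|.$$
Hence $Z\mapsto\pi R+Y_ZR-S_ZY_Z$ maps the ball $\|Z\|_\rho\leq2\|R\|_\rho$ into itself, with Lipschitz constant at most $1/4$. Let $Z$ be the fixed point, $S=S_Z$ and $Y=Y_Z$.

Suppose that $(P+i\eta-A-R)\Psi=F$ and put $\Phi=\pi\Psi+Y\Psi$. We have
$$(P+i\eta-p_a)u_\xi\Psi_{a'}=u_\xi\{d(a,a',\xi)\Psi_{a'}+(R\Psi+F)_{a'}\}.$$
Multiply by $Y_{aa'}(\xi)$ and sum. All series converge absolutely, and $\|YF\|\leq C\|F\|$ by the Cauchy--Schwarz inequality. Since $P$ is closed, we obtain
$$(P+i\eta-A)\Phi=\pi(R\Psi+F)-(Z-S)\Psi+Y(R\Psi+F)=S\Phi+\pi F+YF.$$
Regularity of $A|_\cC+S$ gives $|\Phi|\leq C\|F\|$, hence $|\pi\Psi|\leq C\|F\|+|\Psi|/10$. For $a\notin\cC$ we have
$$\|\Psi_a\|\leq2|\im p_a|^{-1}\big(c_a\|R\|_0|\Psi|+\|F_a\|\big).$$
By the third sum in \eqref{sums}, these channels contribute at most $|\Psi|/10+C\|F\|$ to $|\Psi|$.
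\end{proof}

Being the fixed point of a uniform contraction, $S$ varies continuously with $R$, and also under uniformly small relative changes of the divisors $d$.

The second lemma deals with the resonant terms. Given $N\geq1$, we define the {\it resonance graph} on $\cC\times\Gamma^*$ by joining $(a,\xi)$ and $(a',\xi')$ if $|\xi-\xi'|\leq N$ and $(a,a',\xi-\xi')\notin\cN$. From now on, finite systems carry the weights $c_a=1$.

\begin{lemma}\label{lemshift}
Let $\cC$ have $m$ elements, and assume that each component of the resonance graph has at most $s$ vertices. Then $P-A|_\cC-S$ is unitarily equivalent to $P-A'-R'$. Here $A'$ is a constant, block diagonal matrix with blocks of size at most $s$, its entries are bounded by $\max_\cC|p_a|+sN+\|S\|_0$, and
$$\|R'\|_{\rho'}\leq m^2e^{2\rho'sN}e^{-(\rho-\rho')N}\|S\|_\rho,\qquad0\leq\rho'\leq\rho .$$
\end{lemma}

\begin{proof}
The graph is invariant under translations of $\xi$. A finite component therefore contains each channel at most once. From every translation class choose a component having a vertex with $\xi=0$. Each channel $a$ occurs in exactly one chosen vertex $(a,\xi(a))$, and $|\xi(a)|\leq sN$.

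Let $U={\rm diag}(u_{\xi(a)})$. Then $U^*PU=P+{\rm diag}(\xi_3(a))$. If $|\xi|\leq N$ and $S_{aa'}(\xi)\neq0$, then $a$ and $a'$ lie in the same chosen component and $\xi=\xi(a)-\xi(a')$. In this case $u_{\xi(a)}^*u_\xi u_{\xi(a')}$ is a scalar. These terms go into $A'$, and the terms with $|\xi|>N$ form $R'$.
\end{proof}

\subsection{Finite systems}

Put $q=2\nu+7$, and let $N_0$ be a large constant depending only on the constants in \eqref{dio1}. A {\it family of type} $(N,s)$, where $N\geq N_0$, is a family of systems $A+R(t)$ with $m\leq N^{1/4}$ channels, indexed by a nonempty metric space, such that:
\begin{itemize}
\item $A$ is independent of $t$ and block diagonal, with blocks of size at most $s$ and entries bounded by $N$;
\item $R(t)$ is continuous in the norm $\|\cdot\|_{1/\sqrt N}$, and $\|R(t)\|_{1/\sqrt N}<N^{-qs}$.
\end{itemize}

\begin{lemma}\label{lemfin}
For every such family there are a nonempty open set of parameters and $\eta_0>0$ such that, on this set, $A+R(t)$ is regular at all $0<|\eta|\leq\eta_0$.
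\end{lemma}

\begin{proof}
We first describe one step. Bring each block of $A$ to triangular form by a unitary matrix. Then conjugate it by ${\rm diag}(1,N^{-q},N^{-2q},\dots)$, so that the off-diagonal entries gain a factor $N^{-q}$, and move these entries into $R(t)$. The old $R(t)$ is multiplied by at most $mN^{q(s-1)}$. We may thus assume that
\begin{equation}\label{diag}
A={\rm diag}(p_a),\qquad|p_a|\leq N^2,\qquad\|R(t)\|_{1/\sqrt N}\leq N^{3-q}.
\end{equation}
One of the intervals $(kN^{-2},(k+1)N^{-2}]$, $0\leq k\leq m$, contains none of the numbers $|\im p_a|$. Let $\cC=\{a:|\im p_a|\leq kN^{-2}\}$ and $\delta=N^{-2\nu-2}$. Let $\cN$ consist of the triples with $a'\notin\cC$, and of those with $|\xi|\leq N$ and $|d|>\delta$. Lemma \ref{lemred} applies with $\vartheta=m/\delta$.

A connected set of $m+1$ vertices of the resonance graph would contain some channel twice. This would give $0<|\xi|\leq mN$ with $|\xi_3|\leq m\delta$, contrary to \eqref{dio1}. So Lemma \ref{lemshift} applies with $s=m$. It gives a system $A'(t)+R'(t)$, continuous in $t$, where the entries of $A'(t)$ are bounded by $N^4$ and
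$$\|R'(t)\|_{N^{-2}}\leq e^3Ne^{-\sqrt N}<N^{-4qm}.$$
Given any $t_0$, we move $A'(t)-A'(t_0)$ into $R'(t)$. Near $t_0$ we obtain a family of type $(N^4,m)$ with channel set $\cC$. If the new system is regular at $\eta$, so is the old one. This holds for small $|\eta|$, and for all $\eta$ when $\cC=\cJ$.

We now use induction on $m$, the case $m=0$ being trivial. For each $t_0$, repeat the step near $t_0$. If for some $t_0$ a channel is eventually lost, we apply the induction hypothesis to the smaller family.

Otherwise, for every $t_0$ we reach \eqref{diag} with arbitrarily large $N$ and with all $|\im p_a|\leq1/N$. The operator norm of $R(t_0)$ is then at most $1/N$, so this system is regular at all $|\eta|\geq3/N$. Hence the original system is regular at every $\eta\neq0$.
\end{proof}

\subsection{Proof of Proposition \ref{propA}}

Subtracting $\widehat V(0)$ from both $V$ and $E$, we may assume that $\widehat V(0)=0$. Fix $(V_0,E_0)\in\cU$. It is enough to treat the two cases
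$$\text{(a)}\quad|V_0|_r\leq M,\quad E_0=\cE;\qquad\qquad\text{(b)}\quad|V_0|_r\leq1/\cE,\quad0\leq E_0\leq\cE,$$
for all sufficiently large $\cE$. Below, the constants $C,c$ and the lower bound on $\cE$ depend only on $B,\Gamma,r,M$. The pair $(V,E)$ varies in a small neighborhood of $(V_0,E_0)$, while all weights and index sets are fixed at $(V_0,E_0)$. Put
$$\beta=10^{-3},\qquad\kappa=\cE^{-\beta/2},\qquad N=\cE^{\beta/(20\nu+20)} .$$

\subsubsection{The associated system}

Let $\lambda_{j_*}$ be a Landau level nearest to $E_0$. Define $p_j$ in the closed first quadrant by
$$p_j^2=E-\lambda_j+i\cE^{-2\beta}\delta_{jj_*}.$$
Then $p_j$ is real for $j<j_*$ and imaginary for $j>j_*$, and in both cases $|p_j|^2$ is comparable to $|j-j_*|$. Moreover
\begin{equation}\label{thr}
\cE^{-\beta}\leq|p_{j_*}|\leq C,\qquad\im p_{j_*}\leq\tfrac23|p_j|\quad\text{for }j>j_*.
\end{equation}
We have $H_V^\eta-E=(P+i\eta)^2-{\rm diag}(p_j^2)+\sum_\xi\widetilde V(\xi)u_\xi$. Here $\widetilde V(\xi)=\widehat V(\xi)D(\xi)$ for $\xi\neq0$, and $\widetilde V(0)$ has the single nonzero entry $i\cE^{-2\beta}$ at $(j_*,j_*)$.

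The channels are the pairs $a=(j,\pm)$. If $a'$ has Landau index $j'$, put
$$p_a=\pm p_j,\qquad R_{aa'}(\xi)=\mp(2p_j)^{-1/2}\,\widetilde V_{jj'}(\xi)\,(2p_{j'})^{-1/2},\qquad c_a=|p_j|^{-1/2}(\cE+j)^{-\beta},$$
and $A={\rm diag}(p_a)$. We claim that {\it $H_V^\eta-E$ is invertible if $A+R$ is regular at $\eta$ and at $-\eta$.}

Indeed, let $v=(v_j)\in{\rm Dom}(H)$ and $f=(H_V^\eta-E)v$. Define
$$\Psi_{j,\pm}=\pm(2p_j)^{-1/2}(P+i\eta\pm p_j)v_j,\qquad F_{j,\pm}=\pm(2p_j)^{-1/2}f_j.$$
Then $v_j=(2p_j)^{-1/2}(\Psi_{j,+}+\Psi_{j,-})$ and $(P+i\eta-A-R)\Psi=F$. Also $|\Psi|<\infty$, because $\sum_j(j^2\|v_j\|^2+j\|Pv_j\|^2)<\infty$. Regularity bounds each $\|v_j\|$ by a multiple of $\|f\|$. If $v^>$ is the part of $v$ with $j>J$, then
$$\re\langle v^>,f\rangle\geq(\lambda_J-E-\eta^2)\|v^>\|^2-\|V\|_\infty\|v\|\,\|v^>\|,$$
so $2\|v^>\|\leq\|f\|+\|v\|$ for large $J$. Thus $H_V^\eta-E$ is bounded from below. So is its adjoint $H_V^{-\eta}-E$, which proves the claim.

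\subsubsection{The low Landau levels}

Call a channel {\it low} if $j\leq\cE^{1/8}$. If $a$ and $a'$ are not both low, then
$$(1+j+j')^{-1/36}\leq C(\cE+j)^{-\beta}(\cE+j')^{-\beta}.$$
By Lemma \ref{lemD} and \eqref{dio1}, these entries contribute at most $C$ to $\|R\|_{r/2}$. So does $R(0)$. The remaining entries contribute at most $C\cE^{2\beta}|V|_r$. In case (b) we therefore have
\begin{equation}\label{Rb}
\|R\|_{r/2}\leq C.
\end{equation}

In case (a) we reach \eqref{Rb} by a conjugation. Let $R^{\rm low}$ be the part of $R$ with $a,a'$ low and $0<|\xi|\leq N$. Then $\|R-R^{\rm low}\|_{r/2}\leq C$. A low channel has $p_j=\cE^{1/2}+O(\cE^{-3/8})$. Hence $|d|\geq cN^{-\nu}$ on the support of $R^{\rm low}$, and the entries there are at most $C\cE^{-1/2}|\widehat V(\xi)|$.

Let $Y$ have the coefficients $R^{\rm low}_{aa'}(\xi)/d$, so that $[P-A,Y]=R^{\rm low}$. The weights of the low channels are comparable. So left and right multiplication by $Y$ have norm at most $C\cE^{1/8-1/2}N^\nu\leq\cE^{-1/4}$ with respect to $\|\cdot\|_{r/2}$. We have
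$$(P-A-R)(1+Y)=(1+Y)(P-A-R'),\qquad R'=(1+Y)^{-1}(R-R^{\rm low}+RY),$$
and $\|R'\|_{r/2}\leq C$. The conjugation involves finitely many channels and preserves regularity. We replace $R$ by $R'$.

\subsubsection{The resonances}

Let $\cC$ be the set of channels with $j\leq j_*$. It has at most $C\cE$ elements. Write $\langle p\rangle=1+|p|$. Let $\cN$ consist of the triples with $a'\notin\cC$, and of those with
$$|\xi|\leq N\quad\text{and}\quad|d|>\kappa\max\{\langle p_a\rangle^{-1},\langle p_{a'}\rangle^{-1}\}.$$
We estimate the sums \eqref{sums}, denoting the summation channel by $e$ and its Landau index by $j$. By \eqref{thr} we have $|d|\geq|p_{a'}|/3$ when $a'\notin\cC$. Hence the channels $e\notin\cC$ contribute at most
$$C\sum_{j>j_*}\frac{(\cE+j)^{-2\beta}}{j-j_*}\leq C\cE^{-2\beta}\ln\cE .$$
The two channels with $j=j_*$ contribute at most $C\cE^{-\beta}/\kappa$. For $j<j_*$ we have $|d|\geq|p_e-t|$ with some real $t$ independent of $e$. Distinguishing between $|t|\leq2|p_e|$ and $|t|>2|p_e|$, we get
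$$|p_e|\,|d|\geq\tfrac13\min\{|p_e^2-t^2|,\,p_e^2\},\qquad\text{and also}\qquad|p_e|\,|d|\geq c\kappa .$$
The numbers $p_e^2$ form an arithmetic progression of step $2b$. These channels therefore contribute at most $C\cE^{-2\beta}(\kappa^{-1}+\ln\cE)$. Thus Lemma \ref{lemred} applies with $\vartheta=C\cE^{-\beta/2}$. Since $c_a\leq C$, the resulting series obeys $\|S\|_{r/2}\leq C$ also with unit weights.

\begin{lemma}\label{lem8}
Each component of the resonance graph has at most $8$ vertices.
\end{lemma}

\begin{proof}
Suppose that nine vertices $(a_i,\xi^i)$ form a connected set. After a translation, one of them is $(a,0)$. Put $t=p_a$. Then $|\xi^i|\leq8N$ and $|p_{a_i}-t|\leq CN$, so that $\langle t\rangle\leq CN\langle p_{a_i}\rangle$. Adding the resonance conditions along paths gives $p_{a_i}=t+\xi^i_3+O(N\kappa/\langle t\rangle)$. If $j_i$ is the Landau index of $a_i$, squaring gives
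\begin{equation}\label{quad}
(t+\xi^i_3)^2=E_0-(2j_i+1)b+O(N^2\kappa).
\end{equation}
Thus $\xi^i$ determines $j_i$, and there are at least five distinct points $\xi^i$.

Five points of $\R^3$ are affinely dependent. Choose a minimal dependent subset, labeled $\xi^0,\dots,\xi^k$ with $2\leq k\leq4$. By Cramer's rule there are nonzero integers $n_i=O(N^3)$ with $\sum n_i=0$ and $\sum n_i\xi^i=0$. Put $\Sigma=\sum n_i\,\xi^i\otimes\xi^i\in\Gamma_2^*$.

We claim that $\Sigma\neq0$. Otherwise $\sum n_ig(\xi^i)=0$ for every polynomial $g$ of degree at most two. Take $g=l_1l_2$, where $l_1,l_2$ are affine functions with $l_h(\xi^i)=\delta_{hi}$ for $1\leq i\leq k$. Then $l_h(\xi^0)=-n_h/n_0$, and the sum equals $n_1n_2/n_0\neq0$.

Now multiply \eqref{quad} by $n_i$ and add. We find ${\rm dist}(\omega\cdot\Sigma\omega,2b\Z)\leq CN^5\kappa$, while $|\Sigma|\leq CN^5$. Since $N^{5\nu+5}\kappa=\cE^{-\beta/4}$, this contradicts \eqref{dio2}.
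\end{proof}

We apply Lemma \ref{lemshift} with $s=8$, $\rho=r/2$ and $\rho'=\cE^{-5/2}$. The remainder has norm at most $C\cE^2e^{-rN/4}<\cE^{-40q}$. Everything depends continuously on $(V,E)$. Moving the variation of the constant matrix into the remainder, we obtain a family of type $(\cE^5,8)$ on a neighborhood of $(V_0,E_0)$ in $\cU$. Lemma \ref{lemfin} ends the proof of Proposition \ref{propA}.\qed

\subsection{Right movers and left movers}\label{seckot}

The magnetic translations $(T_\gamma f)(x)=e^{-\frac i2\gamma\cdot(B\times x)}f(x-\gamma)$ commute with $\Pi$, and
\begin{equation}\label{mt}
T_\gamma T_{\gamma'}=e^{iB\cdot(\gamma\times\gamma')}T_{\gamma'}T_\gamma .
\end{equation}
Let $\mathcal M$ be the von Neumann algebra of bounded operators commuting with all $T_\gamma$, $\gamma\in\Gamma$. It has the faithful, normal, semifinite trace $\tau(X)={\rm Tr}(1_QX1_Q)$. In terms of integral kernels,
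$$\|X\|_2^2:=\tau(X^*X)=\int_{\R^3}\int_Q|X(x,y)|^2\,dy\,dx .$$
Write $X^\eta=e^{\eta x_3}Xe^{-\eta x_3}$. For imaginary $\eta$ this is an automorphism of $\mathcal M$ which preserves $\tau$.

Let $\mathcal I$ be the ideal of those $X\in\mathcal M$ with $\tau(|X|)<\infty$, normed by $\|X\|+\tau(|X|)$. For $F\in1+\mathcal I$, the quantity $\tau(\ln|F|)\in[-\infty,\infty)$ is the logarithm of the Fuglede--Kadison determinant. We use two facts from Brown \cite{Br}. It is subharmonic, or identically $-\infty$, along holomorphic families in $1+\mathcal I$. On invertible elements it is smooth, with derivative $\re\tau(F^{-1}\dot F)$.

Assume \eqref{inv} and fix $(V,E)\in\cU'$. Let $E_1$ be a large constant and $K=(H+E_1)^{-2}$. By the diamagnetic inequality, the kernel of $(H+E_1)^{-1}$ is bounded by $e^{-|x-y|}/(4\pi|x-y|)$. Hence $K^\eta=(H^\eta+E_1)^{-2}$ is holomorphic in $\mathcal I$ for $|\re\eta|<1$. With $w=z+E_1$ and $\mu=w^{-2}$ we have, whenever $H^\eta-z$ is invertible and $z$ is near $E$,
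\begin{equation}\label{conv}
(K^\eta-\mu)^{-1}=-w^2-\tfrac12w^3\big\{(H^\eta-z)^{-1}-(H^\eta+z+2E_1)^{-1}\big\}.
\end{equation}
Given a compactly supported $f\in L^2(\R^3)$, put $\Theta=\sum_\gamma|T_\gamma f\rangle\langle T_\gamma f|\in\mathcal I$. Then $\Theta^\eta$ is entire, and
\begin{equation}\label{theta}
\tau(X\Theta^\eta)=\langle f,e^{-\eta x_3}Xe^{\eta x_3}f\rangle,\qquad X\in\mathcal M .
\end{equation}
For real $t$ and $\mu>0$ define
$$F=1-(K+t\Theta)^\eta/\mu,\qquad\ell(t,\mu,\eta)=\tau(\ln|F|).$$
This function is subharmonic in $\eta$ and independent of $\im\eta$. So, if it is finite for one $\eta$, it is finite and convex on $(-1,1)$.

By \eqref{inv} and \eqref{conv}, this applies to $t=0$ and $\mu=(E+E_1)^{-2}$. Hence $\ell(0,\mu,0)>-\infty$, and $K-\mu$ has trivial kernel. This proves Proposition \ref{propB}~(i).

\vspace{0.3cm}

From now on $\cU'$ is open. Around the given point choose an open set $\mathcal O\times I\subset\cU'$, and let $\D$ be the open disc whose diameter is the interval $I$. We take these sets so small that $(H_V^{\pm\eta_0}-z)^{-1}$ is uniformly bounded on $\mathcal O\times\D$. On compactly supported functions define
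$$G(z)=(H_V-z)^{-1},\qquad G_\pm(z)=e^{\mp\eta_0x_3}(H_V^{\pm\eta_0}-z)^{-1}e^{\pm\eta_0x_3},$$
and, for $z\in\D\setminus I$,
\begin{equation}\label{movers}
\Psi_\pm(z)=\begin{cases}G(z)-G_\pm(z),&\im z>0,\\ G_\mp(z)-G(z),&\im z<0.\end{cases}
\end{equation}

\begin{lemma}\label{lemkot}
Let $V\in\mathcal O$.

{\rm i}. For all compactly supported $f,g$, the functions $\langle g,\Psi_\pm(z)f\rangle$ extend holomorphically to $\D$.

{\rm ii}. If $I\cap\sigma(H_V)\neq\emptyset$, then neither $\Psi_+$ nor $\Psi_-$ vanishes identically.
\end{lemma}

\begin{proof}
Define $\mathcal R(\mu)$ and $\mathcal R_\pm(\mu)$ from $K$ in the same way as $G$ and $G_\pm$ were defined from $H_V$. By analyticity in $\eta$, the operator $e^{-\eta x_3}(H^\eta+z+2E_1)^{-1}e^{\eta x_3}$ does not depend on $\eta$. So \eqref{conv} gives $\mathcal R-\mathcal R_\pm=-\frac12w^3(G-G_\pm)$, and we may work with $K$. Let $I'$ be the image of $I$ in the variable $\mu$.

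(i). Where $F$ is invertible, the slope $\partial_\eta\ell$ is locally constant in $(t,\mu,\eta)$. Indeed, let $\dot F$ be the derivative in any of these three variables. Then $\tau(F^{-1}\dot F)$ is holomorphic in $\eta$ and independent of $\im\eta$, hence locally constant in $\eta$.

Let $s$ be the slope at $t=0$, $\mu\in I'$, $\eta=\eta_0$. Take $0\leq\varphi\in C_0^\infty(I')$. For small $|t|$, convexity gives
\begin{equation}\label{kot}
\int\varphi(\mu)\{\ell(t,\mu,0)-\ell(t,\mu,\eta_0)+s\eta_0\}\,d\mu\geq0 .
\end{equation}
At $t=0$ we have equality, because by \eqref{inv} the slope equals $s$ on all of $(0,\eta_0]$.

The first term in \eqref{kot} is $\tau(h(K+t\Theta))$, where $h(\lambda)=\int\varphi(\mu)\ln|1-\lambda/\mu|\,d\mu$ is smooth and $h(0)=0$. Its derivative at $t=0$ is $\tau(h'(K)\Theta)$, as one sees by approximating $h$ with polynomials in $C^1$. The derivative of the left side of \eqref{kot} must vanish at the minimum $t=0$. By \eqref{theta} this means
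$$\lim_{\delta\downarrow0}\int\varphi(\mu)\re\langle f,\mathcal R(\mu+i\delta)f\rangle\,d\mu=\int\varphi(\mu)\re\langle f,\mathcal R_+(\mu)f\rangle\,d\mu .$$
For real $\mu$, the operator $\mathcal R_-$ is the formal adjoint of $\mathcal R_+$. By polarization, the identity
$$\mathcal R(\mu+i0)+\mathcal R(\mu-i0)=\mathcal R_+(\mu)+\mathcal R_-(\mu)$$
holds for all matrix elements, in the sense of distributions on $I'$. So the two lines of \eqref{movers}, written for $K$, have the same boundary values. They therefore continue each other \cite[Theorem 3.1.12]{Ho}.

(ii). Suppose that $\Psi_+=0$; the other case is the same. Then $\mathcal R=\mathcal R_+$ on one side of $I'$. For such $\mu$ put $X=\mathcal R(\mu)+1/\mu=\mu^{-1}K\mathcal R(\mu)$. The weighted kernel $e^{\eta_0(x_3-y_3)}X(x,y)$ is the kernel of $\mu^{-1}K^{\eta_0}(K^{\eta_0}-\mu)^{-1}$, whose $\|\cdot\|_2$ norm is bounded uniformly in $\mu$.

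Next, $(n+1)\tau(K^n[x_3,K])=\partial_\eta\tau((K^\eta)^{n+1})=0$. Hence $\tau(g(K)[x_3,K])=0$ for all continuous $g$. Since $[x_3,X]=-\mathcal R[x_3,K]\mathcal R$, we obtain
$$\int_{\R^3}\int_Q(x_3-y_3)|X(x,y)|^2\,dy\,dx=\tau(X^*[x_3,X])=0 .$$
The inequality $e^u\geq1+u$ now shows that $\|X\|_2$ is also bounded uniformly in $\mu$. Let $n_K$ be the spectral measure of $K$ with respect to $\tau$. We have found that $\int\lambda^2|\lambda-\mu|^{-2}dn_K(\lambda)$ stays bounded as $\mu$ approaches $I'$. By Stieltjes inversion $n_K(I')=0$. Since $\tau$ is faithful, $I\cap\sigma(H_V)=\emptyset$.
\end{proof}

\subsection{Proof of Proposition \ref{propB} {\it (ii)}}

Lemma \ref{lemkot}~(i) holds for {\it all} $V\in\mathcal O$. We show that this forces $\Psi_+$ or $\Psi_-$ to vanish.

\subsubsection{A pairing}

Let $\cX_\pm$ be the space of holomorphic maps $\psi:\D\to C^\infty(\R^3)$ for which all the seminorms
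$$\sup_{z\in\D\setminus I}|\im z|^3\,\|\Pi^\alpha\psi(z)\|_{L^2(\{\pm x_3\,{\rm sign}(\im z)>-n\})},\qquad\alpha\in\N_0^3,\quad n\in\N,$$
are finite. Let $\mathcal D$ be the algebra of operators $\sum w_\alpha\Pi^\alpha$ with smooth periodic coefficients. It acts on $\cX_\pm$.

Let $\mathcal H^k=\{u:\Pi^\alpha u\in L^2,\ |\alpha|\leq k\}$. By elliptic regularity, $G(z)$ is bounded on $\mathcal H^k$ by $C_k/|\im z|$, and $G_\pm(z)$ is uniformly bounded on $e^{\mp\eta_0x_3}\mathcal H^k$. Recall also that a holomorphic function on $\D$ which is bounded by $|\im z|^{-3}$ obeys a uniform bound on each compact subset. (Multiply it by $(z-z_1)^3(z-z_2)^3$ and use the maximum principle on the disc with real diameter $[z_1,z_2]$.) Hence Lemma \ref{lemkot} gives, for $f,g\in C_0^\infty(\R^3)$,
$$\psi:=\Psi_+f\in\cX_+,\qquad\phi:=\Psi_-g\in\cX_-,\qquad(H_V-z)\psi=(H_V-z)\phi=0 .$$

Let $W$ be a real trigonometric polynomial. By the resolvent identity and the same bounds, $\psi$ and $\phi$ are differentiable in $\cX_\pm$ with respect to $V$, in the direction $W$. The derivatives $\psi^W$ and $\phi^W$ are obtained by replacing each of the operators $X=G,G_\pm$ in \eqref{movers} with $-XWX$. We extend them linearly to complex $W$. Note that $(H_V-z)\psi^W=-W\psi$.

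Take $\varphi\in C_0^\infty(I)$, with an almost analytic extension $\widetilde\varphi\in C_0^\infty(\D)$. For every $h$ holomorphic in $\D$,
\begin{equation}\label{stokes}
\int\varphi(E)h(E)\,dE=\pm2i\int_{\pm\im z>0}\bar\partial\widetilde\varphi(z)\,h(z)\,d^2z,\qquad\bar\partial\widetilde\varphi=O(|\im z|^\infty).
\end{equation}
For $u\in\cX_-$ and $v\in\cX_+$ put
$$\varrho_{u,v}(x)=\int\varphi(E)\,\overline{u(E,x)}\,v(E,x)\,dE .$$
Apply \eqref{stokes} to $h(z)=\overline{u(\bar z,x)}v(z,x)$, with the upper sign if $x_3>0$ and the lower sign otherwise. We see that $\|\varrho_{u,v}\|_{L^1(\R^3)}$ is bounded by a product of seminorms of $u$ and $v$ with $\alpha=0$. Define $(u,v)=\int\varrho_{u,v}\,dx$.

We have $\varrho_{u,\Pi_kv}-\varrho_{\Pi_ku,v}=-i\partial_k\varrho_{u,v}$. Hence $(u,Lv)=(L^*u,v)$ for all $L\in\mathcal D$. Finally, put
$$\Lambda(L):=(\phi,L\psi),\qquad L\in\mathcal D .$$
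We say that $L$ is {\it null} if $\Lambda(L)=0$ for all $V\in\mathcal O$ and all $\varphi,f,g$. Clearly $\Lambda([H_V,L])=0$. Moreover
$$\Lambda(W)=-(\phi,(H_V-z)\psi^W)=-((H_V-z)\phi,\psi^W)=0 .$$
By density, all operators of order zero are null.

\subsubsection{All differential operators are null}

Write $\{L,L'\}=LL'+L'L$.

\begin{lemma}\label{lemosc}
Let $\xi_0\in\Gamma^*\setminus\{0\}$. Assume that $L\in\mathcal D$ commutes with $e_{\xi_0}$, and that $e_{-n\xi_0}L$ is null for all $n\in\N$. Then $\{L,(\xi_0\cdot\Pi)^2\}$ is null.
\end{lemma}

\begin{proof}
Let $\xi=n\xi_0$. Differentiate the identity $\Lambda(e_{-\xi}L)=0$ with respect to $V$. By linearity we may use the direction $e_\xi$, and we get
\begin{equation}\label{der}
(\phi^{e_{-\xi}},e_{-\xi}L\psi)+(L^*\phi,e_{-\xi}\psi^{e_\xi})=0 .
\end{equation}
Put $Y=2\xi\cdot\Pi+H_V-z$ and $J=\sum_{k=0}^4(-1)^k|\xi|^{-2k-2}Y^k$. Then $(H_V-z)e_\xi J=e_\xi(1+|\xi|^{-10}Y^5)$. For each $X=G,G_\pm$ this gives
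$$Xe_\xi Xf=e_\xi JXf-|\xi|^{-10}Xe_\xi Y^5Xf .$$
Let $Z=\xi_0\cdot\Pi/|\xi_0|$. Since $(H_V-z)\psi=0$, we obtain
$$\psi^{e_\xi}=-e_\xi\big(|\xi|^{-2}-2|\xi|^{-3}Z+4|\xi|^{-4}Z^2\big)\psi+O(|\xi|^{-5})$$
in the seminorms with $\alpha=0$. The same formula holds for $\phi^{e_{-\xi}}$, with $-\xi$ and $-Z$ in place of $\xi$ and $Z$. So \eqref{der} becomes
$$2|\xi|^{-2}\Lambda(L)+2|\xi|^{-3}\Lambda([Z,L])+4|\xi|^{-4}\Lambda(\{L,Z^2\})=O(|\xi|^{-5}).$$
Letting $n\to\infty$, we see that all three coefficients vanish.
\end{proof}

{\it Order one.} Apply the lemma to a smooth periodic function $L=w$. We have $\{w,Z^2\}=2ZwZ+[Z,[Z,w]]$, and the last term has order zero. By polarization, $\Pi_kw\Pi_l+\Pi_lw\Pi_k$ is null. So is $\{\{w,\Pi_k\},\Pi_l\}$, which is twice this operator up to a term of order zero. Now
$$[H_V,\{w,\Pi_l\}]=-i\sum_k\{\{\partial_kw,\Pi_k\},\Pi_l\}+\{w,[H_V,\Pi_l]\},$$
where $[H_V,\Pi_1]=-2ib\Pi_2+i\partial_1V$ and $[H_V,\Pi_2]=2ib\Pi_1+i\partial_2V$. Since $b\neq0$, the operators $w\Pi_1$ and $w\Pi_2$ are null.

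Next, $\Lambda([H_V,e_\xi])=0$ gives $\xi_3\Lambda(e_\xi\Pi_3)=0$. So $e_\xi\Pi_3$ is null for $\xi\neq0$. For $\xi=0$, note that the vector field $\varrho_{\phi,\Pi\psi}+\varrho_{\Pi\phi,\psi}$ is integrable and divergence free. Its integral $2\Lambda(\Pi)$ is therefore zero. Thus all operators of order one are null.

\vspace{0.3cm}

{\it Higher orders.} Let $n\geq2$, and assume that all operators of order less than $n$ are null. Apply the lemma to $L=w(v\cdot\Pi)^{n-2}$, where $v$ is a unit vector orthogonal to $\xi_0$. The directions of $\Gamma^*$ are dense in the sphere. Hence $w(v\cdot\Pi)^{n-2}(v'\cdot\Pi)^2$ is null for all orthonormal pairs $v,v'$.

The operator $w(v\cdot\Pi)^{n-2}\Pi^2$ is null too, because $\Pi^2\psi=(z-V)\psi$ and the factor $z$ can be absorbed into $\varphi$. Subtracting two terms of the previous kind, we find that $w(v\cdot\Pi)^n$ is null. Up to lower order terms, these operators span all operators of order $n$. By induction, every $L\in\mathcal D$ is null.

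\subsubsection{Conclusion}

Fix $V\in\mathcal O$ and $x\in\R^3$. For $(y,t)\in\R^3\times\R$ define
$$U(y,t)=\sum_{\gamma\in\Gamma}\int\varphi(E)\cosh(t\sqrt E)\,\overline{(T_\gamma\phi)(E,x)}\,(T_\gamma\psi)(E,y)\,dE .$$
Use \eqref{stokes} with the upper sign for $\gamma_3\leq0$ and the lower sign for $\gamma_3>0$. The Sobolev and Cauchy--Schwarz inequalities show that the series converges absolutely with all its derivatives, locally uniformly in $x,y,t$. The sum solves the elliptic equation $(H_V-\partial_t^2)U=0$.

At $y=x$ we have $\Pi_y^\alpha U=\sum_\gamma\varrho_{\phi,\Pi^\alpha\psi}(x-\gamma)$, where the test function is $\varphi(E)\cosh(t\sqrt E)$. This is a continuous periodic function of $x$. Its Fourier coefficients vanish, because $e_\xi\Pi^\alpha$ is null. So $U$ vanishes to infinite order at $(x,0)$. By Aronszajn's theorem \cite{Ar}, a smooth function on a connected open set which locally obeys $|\Delta U|\leq C(|\nabla U|+|U|)$ and has a zero of infinite order vanishes identically. Taking $t=0$, we obtain
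$$\sum_\gamma k_\gamma(x,y)=0,\qquad k_\gamma(x,y):=\int\varphi(E)\,\overline{(T_\gamma\phi)(E,x)}\,(T_\gamma\psi)(E,y)\,dE .$$
Replace $f$ by $T_{\gamma'}f$, which turns $\psi$ into $T_{\gamma'}\psi$, and then apply $T_{\gamma'}^{-1}$ in the variable $y$. By \eqref{mt},
\begin{equation}\label{twist}
\sum_\gamma e^{iB\cdot(\gamma\times\gamma')}k_\gamma(x,y)=0\qquad\text{for all }\gamma'\in\Gamma .
\end{equation}

The characters in \eqref{twist} form a dense subgroup of the dual torus of $\Gamma$. Otherwise some $\gamma\neq0$ would obey $B\times\gamma\in\Gamma^*$. This vector is orthogonal to $\omega$, so it is zero by \eqref{dio1}. Then $\gamma$ is parallel to $\omega$, and any nonzero $\xi\in\Gamma^*$ orthogonal to $\gamma$ violates \eqref{dio1}.

The sequence $k_\gamma$ is summable, so \eqref{twist} gives $k_0=0$. Since $\varphi$ is arbitrary, $\overline{\phi(E,x)}\psi(E,y)=0$ for all $E\in I$ and all $x,y$. By analyticity, $\Psi_-g=0$ or $\Psi_+f=0$. This holds for all $f$ and $g$, so one of $\Psi_\pm$ vanishes identically. By Lemma \ref{lemkot}~(ii), $I\cap\sigma(H_V)=\emptyset$. This proves Proposition \ref{propB}, and with it Theorem \ref{thm1}.\qed

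\section{Proof of Corollary \ref{cor}}

Let $\mathcal O_n$ be the set of pairs $(B,V)$, with $V\in C^k$, such that $\sigma(H_{B,V})$ does not contain $[n,\infty)$. A point of the resolvent set keeps a positive distance from the spectrum under small changes of a constant field \cite{AS,N1,N2}; see also \cite[Section 4.1]{Co}. The same is true for uniformly small changes of $V$. So $\mathcal O_n$ is open.

If $B$ is Diophantine, the section of $\mathcal O_n$ at $B$ contains the set $\mathcal G$ of Theorem \ref{thm1}. This set is dense in $\cV_r$, hence in $C^k$, and (i) follows. The Diophantine fields are dense, so $\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set of pairs. The Kuratowski--Ulam theorem gives (ii).\qed

\section{Proof of Theorem \ref{thm2}}

We keep the coordinates and the trace $\tau$ of Section 2, and assume that $\widehat V(0)=0$. Let $a>0$ be such that $a\omega\in\Gamma$, and put $T=e^{-iaP}$. By \eqref{mt}, $T$ lies in the center of $\mathcal M$. Let $\mathsf P_E$ be the spectral projection of $H$ for $(-\infty,E]$. The number $\tau(T\mathsf P_E)$ is a Fourier coefficient of the counting function with respect to the quasi-momentum along the field. As in \cite{DT,HM}, we show that such coefficients vanish in gaps, and that at high energy they cannot all vanish.

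\subsection{Energies in a gap}

Let $E\notin\sigma(H)$. For real $s$, the operator $H^{is}=H-2sP+s^2$ is norm resolvent continuous in $s$. So for small $s$ the projection $\mathsf P_E^{is}$ is norm close to $\mathsf P_E$, and the two are unitarily equivalent in $\mathcal M$. Since $T$ is central and $T^{is}=e^{ias}T$, we get
$$\tau(T\mathsf P_E)=\tau(T^{is}\mathsf P_E^{is})=e^{ias}\tau(T\mathsf P_E).$$
Thus $\tau(T\mathsf P_E)=0$. On the other hand, we will prove that
\begin{equation}\label{friedel}
\tau(T\mathsf P_E)=-\frac{|Q|}{2\pi^2a^2}\sqrt E\,\cos(a\sqrt E)+o(\sqrt E),\qquad E\to\infty .
\end{equation}
Both statements also hold with $2a$ in place of $a$, and $\max\{|\cos\theta|,|\cos2\theta|\}\geq1/2$. So \eqref{friedel} implies the theorem.

\subsection{High energies}

For a matrix function $m(P)$ acting on the Landau index we have $\tau(m(P))=\frac{|Q|b}{4\pi^2}\int{\rm tr}\,m(p)\,dp$. If $p^2\leq E$, the number of $j$ with $p^2+\lambda_j\leq E$ equals $y+\chi(y)$. Here $y=(E-p^2)/2b$, and $\chi$ is bounded and periodic with mean zero. Integrate against $e^{-iap}$ over $p^2\leq E$. The term $y$ gives the main term of \eqref{friedel}, up to $O(1)$. The term $\chi(y)$ gives $O(\ln E)$, by one integration by parts on $|p|\geq1$. This proves \eqref{friedel} for $H_0=\Pi^2$.

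It remains to compare $H$ with $H_0$. Denote their resolvents by $G$ and $G_0$. Fix $\delta\in(0,1)$ and let $E\geq1/\delta$. The density of states of $H_0$ is proportional to $\sum_j(\lambda-\lambda_j)_+^{-1/2}$. It gives mass at most $C(d\sqrt\lambda+\sqrt d)$ to an interval of length $d$ in $[0,\lambda]$. Hence
\begin{equation}\label{hs}
\|G_0(z)\|_2^2\leq C\sqrt E/d\qquad\text{if }\ |z|\leq2E,\quad d:={\rm dist}(z,[-\|V\|_\infty,\infty))\geq c\delta,
\end{equation}
with $C$ independent of $\delta$.

We claim that, if $z-E$ stays in a compact subset of $\mathbb C\setminus\R$, then
\begin{equation}\label{small}
\|G_0VG_0\|_2^2=o(\sqrt E).
\end{equation}
The kernel of $G_0G_0^*$ is constant on the diagonal. So $\|WG_0\|_2^2=|Q|^{-1}\|W\|_{L^2(Q)}^2\|G_0\|_2^2$ for bounded periodic $W$. By approximation in $L^2(Q)$, it is enough to prove \eqref{small} for $e_\xi$, $\xi\neq0$, in place of $V$. The left side is then proportional to
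$$\int\sum_{j,j'}\frac{|D_{jj'}(\xi)|^2}{|(p+\xi_3)^2+\lambda_j-z|^2\,|p^2+\lambda_{j'}-z|^2}\,dp .$$
Let $\xi_\perp\neq0$. By Lemma \ref{lemD}, the sum over $j$ is at most $C(1+j')^{-1/18}|p^2+\lambda_{j'}-z|^{-2}$. Each fixed $j'$ contributes $O(1)$, so \eqref{hs} gives the claim. If $\xi_\perp=0$, then $D(\xi)=1$ and $\xi_3\neq0$. The double sum is at most $C(1+|2p\xi_3+\xi_3^2|)^{-2}$, and its integral is bounded. This proves \eqref{small}.

Now write
$$G-G_0=-G_0VG_0+G_0VG_0(1-VG)VG_0 .$$
The kernel of $TG_0^2$ is constant on the diagonal and $\widehat V(0)=0$, so $\tau(TG_0VG_0)=0$. Therefore
\begin{equation}\label{diff}
|\tau(T(G-G_0))|\leq C_\delta\|G_0VG_0\|_2\|G_0\|_2\leq C_\delta\sqrt E/d^2 .
\end{equation}
In the situation of \eqref{small}, the middle term is $o(\sqrt E)$. All of this also holds with $1$ in place of $T$.

Let $n=\lceil E/\delta\rceil$ and
$$h(\lambda)=\frac1{1+(\lambda/E)^{2n}}=-\sum_{-n<k\leq n}\frac{z_k}{2n}\,\frac1{\lambda-z_k},\qquad z_k=Ee^{i\pi(2k-1)/2n}.$$
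For large $E$ the pole $z_k$ has $d\geq c\delta(1+|k|)$, and $z_k-E\to i\pi\delta(k-\frac12)$ for fixed $k$. By \eqref{diff} and dominated convergence,
\begin{equation}\label{smooth}
\tau(Th(H))-\tau(Th(H_0))=o(\sqrt E).
\end{equation}
On the spectra of both operators,
$$|h(\lambda)-1_{\{\lambda\leq E\}}|\leq Cg(\lambda),\qquad g(\lambda):=\delta\,\im(\lambda-E-i\delta)^{-1}.$$
By \eqref{hs} we have $\tau(g(H_0))\leq C\delta\sqrt E$, and by \eqref{diff} we have $\tau(g(H))=\tau(g(H_0))+o(\sqrt E)$. Replacing $h$ by the sharp cutoff in \eqref{smooth} thus costs at most $C\delta\sqrt E+o(\sqrt E)$. Since $\delta$ is arbitrary, \eqref{friedel} follows.\qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lemD}}

After a rotation of $(\Pi_1,\Pi_2)$ and a scaling, $|D_{jj'}(\xi)|=|\langle h_j,e^{iks}h_{j'}\rangle|$. Here $h_j(s)$ are the normalized Hermite functions and $k=|\xi_\perp|/\sqrt b$. We may assume that $n:=j'\geq\max\{j,1\}$.

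Let $p=-id/ds$, and define $t$ by $-2kt=k^2+2(n-j)$. We have $(p^2+s^2)e^{iks}=e^{iks}(p^2+s^2+2kp+k^2)$. With $\chi(p)=(p-t+im)^{-1}$ and $m\geq1$, the eigenvalue equations give
$$\big\langle h_j,e^{iks}\{2k(p-t)\chi(p)+[s^2,\chi(p)]\}h_n\big\rangle=0 .$$
Now $(p-t)\chi=1-im\chi$ and $[s^2,\chi]=2i\chi's-\chi''$. Since $\|sh_n\|\leq C\sqrt n$, we get
$$|\langle h_j,e^{iks}h_n\rangle|\leq\|m\chi(p)h_n\|+Ck^{-1}m^{-2}\sqrt n .$$
The function $h_n$ is an eigenfunction of the Fourier transform, and $\|h_n\|_{L^3}\leq Cn^{-1/12}$ by \cite[Lemma 1.5.2]{Th}. By H\"older's inequality, the first term is at most $\|m\chi\|_{L^6}\|h_n\|_{L^3}\leq Cm^{1/6}n^{-1/12}$. The choice $m=n^{1/3}$ gives the bound $C(n^{-1/36}+k^{-1}n^{-1/6})$.\qed

\subsection{Almost every field is Diophantine}

The set of $\omega$ with $|\xi\cdot\omega|\leq|\xi|^{-4}$ or $|\xi\times\omega|\leq|\xi|^{-4}$ has measure $O(|\xi|^{-5})$. This is summable over $\Gamma^*$, so \eqref{dio1} holds almost everywhere by the Borel--Cantelli lemma.

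For \eqref{dio2}, restrict $b$ to a compact subset of $(0,\infty)$. Let $\Sigma\in\Gamma_2^*\setminus\{0\}$ and $0<\delta<1$. The set $\{|x|\leq1:|x\cdot\Sigma x|\leq\delta\}$ has volume $O(\sqrt\delta)$, as one sees by integrating first along an eigenvector whose eigenvalue has the largest modulus. By homogeneity, the set of $\omega$ with $|\omega\cdot\Sigma\omega|\leq\delta$ also has measure $O(\sqrt\delta)$.

For any other $\omega$, the set of $b$ with ${\rm dist}(\omega\cdot\Sigma\omega/2b,\Z)\leq\delta^2$ has measure $O(\delta)$. So this inequality holds on a set of fields of measure $O(\sqrt\delta)$, and the distance is nonzero almost everywhere. Take $\delta=|\Sigma|^{-14}$ for large $\Sigma$. Since $\sum|\Sigma|^{-7}$ converges over a six dimensional lattice, \eqref{dio2} holds almost everywhere with $\nu=28$.

\end{document}
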